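# Waring's problem with $4k$ summands: the exact value of $G(2^j)$ for large $j$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for all sufficiently large $k$, one has $G(k)=4k$ if $k$ is a power of $2$, and $G(k)\le 3.97k$ otherwise. This determines $G(k)$ for infinitely many $k$.

## 1. Introduction

Let $G(k)$ be the least $s$ such that every sufficiently large integer is a sum of at most $s$ positive $k$th powers. For $k\ge2$ only two values have been known: $G(2)=4$ (Lagrange) and $G(4)=16$ (Davenport [Da], 1939). A congruence argument [HW, Theorem 396] gives
$$G(k)\ge 4k\qquad(k=2^j,\ j\ge2).\tag{1.1}$$
A conjecture going back to Hardy and Littlewood predicts that $G(k)\le4k$ for every $k$.

Vinogradov proved $G(k)\ll k\log k$. Building on Vaughan [V1] and Wooley [W1], Brüdern and Wooley [BW2] obtained $G(k)\le\lceil k(\log k+4.20032)\rceil$. In November 2026 Chow and Dietmann [CD] proved $G(k)\ll k$ and announced $G(k)\le8.4k$. Davidson [D1] proved $G(k)<6.873k$ for all $k$. For large $k$, the best bound I know of is
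$$\limsup_{k\to\infty}G(k)/k\le 6.216216302,$$
due to Davidson [D2], who builds in part on a preprint of Wooley [W3]. We bring the coefficient below the threshold $4$.

**Theorem 1.** *There is a $k_0$ such that, for all $k\ge k_0$,*
$$G(k)=4k\ \text{ if $k$ is a power of $2$},\qquad G(k)\le3.97k\ \text{ otherwise}.$$

I have not computed $k_0$, and nothing is claimed for small $k$.

**Method.** If a moment of a suitably factorable Weyl sum is too large, then its large values accumulate in cosets of $u^{-k}\mathbb Z/\mathbb Z$. Chow and Dietmann limit this by the Halász–Montgomery method on one coset. We use three moduli at once. Section 5 shows that an excessive moment forces the Weyl sum, on a large product set, to correlate with a function $\phi_{12}(a_1,a_2)\phi_{13}(a_1,a_3)\phi_{23}(a_2,a_3)$.

Section 4 bounds such correlations by an argument that resembles the entangled moment estimate of Brüdern and Wooley for pairs of quartic forms [BW1, Lemma 2.3]. They sort Fourier coefficients by size, treat each range by a different estimate with a diagonal and an off-diagonal term, and check that the ranges overlap. We do the same for three entangled kernels, with singular values in place of Fourier coefficients and a different modulus for each range. The removal of slim sets in Section 5 is in the spirit of their arithmetic mollifier [BW1, §4].

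**Quoted results.** Write $e(y)=e^{2\pi iy}$, and let $\xi$ denote an arbitrarily small positive number.

**(V)** Vinogradov's mean value theorem [BDG, W2]:
$$\int_{[0,1]^r}\Big|\sum_{|h|\le H}e(\theta_1h+\dots+\theta_rh^r)\Big|^{r(r+1)}d\theta\ll H^{r(r+1)/2+\xi}.$$

**(W)** [B, Theorem 5] If $(a,q)=1$ and $|\alpha-a/q|\le q^{-2}$, then
$$\sum_{y\le U}e(\alpha y^k)\ll U^{1+\xi}(q^{-1}+U^{-1}+qU^{-k})^{1/(k(k-1))}.$$

**(S)** [V2, Theorems 4.2 and 4.6, Lemma 4.3] Put $S(q,a)=q^{-1}\sum_{y\le q}e(ay^k/q)$. Then $S(q,a)\ll(q/(q,a))^{-1/k}$, and $S(p,a)\ll p^{-1/2}$ for primes $p\nmid a$. For $k\ge3$, the singular series
$$\mathfrak S_s(M)=\sum_q\sum_{a\bmod q,\ (a,q)=1}S(q,a)^se(-aM/q)$$
is $\gg1$ if $s\ge4k$, and also if $s\ge3k/2$ and $k$ is not a power of $2$.

## 2. The Weyl sums

Throughout, $k$ is large, and the integer $Y$ is large in terms of $k$ and $n$. Constants in $\ll$ may depend on $k,n,\xi$, and $o(1)$ refers to $Y\to\infty$. Put $P=Y^n$ and $N=\lfloor Y/(\log Y)^2\rfloor$.

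Take $n$ disjoint sets, called *classes*, each consisting of $N$ primes in $(Y/2,Y]$. Let $x$ be the product of one uniformly random prime from each class. A *partial product* $z$ is a product of at most one prime from each class, and $\omega(z)$ is its number of prime factors. There are at most $P$ partial products, and $\ll N^i$ of them have $\omega(z)=i$. Put
$$g_z(\alpha)=\mathbb E\big(e(\alpha x^k)\ \big|\ z\text{ divides }x\big),\qquad g=g_1,\qquad A_z=z^{-k}\mathbb Z/\mathbb Z=\bigoplus_{p\mid z}A_p.$$
Then $g_z$ is invariant under translation by $A_z$.

Let $I_s(n,Y)$ be the maximum of $\int_0^1|g|^s$ over all choices of classes. A change of variable gives
$$\int_0^1|g_z|^s\le I_s(n-\omega(z),Y).\tag{2.1}$$
For real $s\ge0$ define
$$\Theta_s(n)=kn+\limsup_{Y\to\infty}\frac{\log I_s(n,Y)}{\log Y},\qquad\Delta(s)=\limsup_{n\to\infty}\frac{\Theta_s(n)}n.$$
Then $0\le\Theta_s(n)\le kn$, and $\Delta$ is nonincreasing. Theorem 1 follows from the next estimate.

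**Theorem 2.** *For all large $k$ one has $\Delta(3.965k)\le k^{-3}$.*

## 3. Exponential sums to powerful moduli

Put $m_2=3/2$ and $\sigma_2=1/4$. For $r\ge3$ put $m_r=(r^2+1)/(r+1)$ and $\sigma_r=1/(r(r+1))$. Define
$$\sigma(m)=\begin{cases}1-m/2&(0\le m\le m_2),\\ (3-m)/6&(m_2\le m\le m_3),\\ \sigma_r\min(1,r+1-m)&(m_r\le m\le m_{r+1},\ r\ge3).\end{cases}$$
This function is continuous and nonincreasing. It satisfies $\sigma(m_r)=\sigma_r$, and $\sigma(m)\ge1/(12m^2)$ for $m\ge1$. For a partial product $u$, write
$$S_u(\alpha)=P^{-1}\sum_{y\le P,\ (y,u)=1}e(\alpha y^k).$$

**Lemma 3.1.** *Let $(a,q)=1$, $q\mid u^k$ and $q\le P^m$, where $m\le k/2$. If $q\mid u$, then $S_u(a/q)\ll q^{-1/2}+u/P$. If $q\nmid u$, then $S_u(a/q)\ll uP^{\xi-\sigma(m)}$.*

The proof uses Postnikov's reduction of the degree, as in [CD, D1]. For $r\ge3$ it then follows Heath-Brown's derivative estimate [HB].

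*Proof.* The first claim follows from (S) on splitting the sum into complete periods modulo $u$.

For the second, assume as we may that $q=P^m$. Take $r=1$ if $m\le m_2$, and otherwise choose $r$ with $m_r\le m\le m_{r+1}$. Then $r<k$. Let $d$ be the least positive multiple of $u$ with $q\mid d^{r+1}$, and put $q_1=q/(q,d^r)$. Then
$$d\le uP^{m/(r+1)},\qquad q_1\mid d,\qquad q_1\ge u^{-r}P^{m/(r+1)}.\tag{3.1}$$
Since $\sigma(m)\le1-m/(r+1)$, the claim is trivial if $d>P$. So suppose $d\le P$, and put $H=\lceil P/d\rceil$. Modulo $1$,
$$\frac{a(y+dh)^k}q\equiv\sum_{j=0}^r\theta_j(y)h^j,\qquad\theta_j(y)=\frac aq\binom kjy^{k-j}d^j.$$
Here $\theta_r(y)=a_1y^{k-r}/q_1$ with $(a_1,q_1)=1$. The number $q_1$ has at most $n$ prime factors, all exceeding $k$. Hence:

$(*)$ As $y$ runs over the reduced residues modulo $d$, the number $\theta_r(y)$ runs over reduced fractions with denominator $q_1$, taking each value modulo $1$ at most $O(d/q_1)$ times.

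Note also that $\sum_{1\le h\le H}(h,q_1)\ll H$. We split the sum into residue classes modulo $d$.

If $r=1$, then $q_1>1$, because $q$ is not squarefree. Summing geometric progressions and using $(*)$ gives $S_u(a/q)\ll dP^{-1}\log P$, which suffices.

If $r=2$, the squared modulus of the sum over the class of $y$ is
$$\ll H+\sum_{1\le h\le H}\min(H,\|2h\theta_2(y)\|^{-1}).$$
By $(*)$ and Cauchy's inequality, $S_u(a/q)\ll(H^{-1}+q_1^{-1})^{1/2}\log P$. This suffices by (3.1), since $m\ge3/2$.

Now let $r\ge3$ and $w=r(r+1)$. Let $T(\theta)$ be the maximum of $|\sum_he(\theta_1h+\dots+\theta_rh^r)|$ over subintervals of $[-H,H]$. The sum over a residue class has modulus at most $T(\theta(y))$ for each of its $\gg H$ members $y\le P$.

Divide $(\mathbb R/\mathbb Z)^r$ into $H^{w/2}$ boxes $B$ with sides $H^{-1},\dots,H^{-r}$. By partial summation, $T$ varies by a bounded factor on each box. By (V) and completion, $\sum_B\sup_BT^w\ll H^{w+\xi}$. Let $P\nu(B)$ be the number of $y\le P$ with $(y,u)=1$ and $\theta(y)\in B$. Hölder's inequality gives
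$$S_u(a/q)\ll H^{-1}\sum_B\nu(B)\sup_BT\ll P^\xi\Big(\sum_B\nu(B)^2\Big)^{1/w}.$$

By $(*)$, the $y$ counted by a given box lie in $\ll d(q_1^{-1}+H^{-r})$ classes modulo $d$. Moreover,
$$\theta_{r-1}(y+dh)\equiv\theta_{r-1}(y)+rh\theta_r(y)\pmod1.$$
So if $y$ and $y+dh$ are counted by the same box, then $\|rh\theta_r(y)\|\le H^{-1}$. For $h\ne0$, this holds for $\ll P(H^{-1}+(h,q_1)/q_1)$ values of $y$, by $(*)$. There are therefore $\ll P(1+H/q_1)$ such pairs $y,y+dh$. By Cauchy's inequality over the classes, (3.1), and $m\ge(r+1)/2$,
$$\sum_B\nu(B)^2\ll(q_1^{-1}+H^{-r})(q_1^{-1}+H^{-1})\ll u^{2r}P^{-\min(1,r+1-m)}.\qquad\blacksquare$$

For $0<\mu\le1$ define the nondecreasing function
$$\lambda(\mu)=\tfrac12\min\Big\{1,\ \min_{r\ge2}(m_r\mu+\sigma_r)\Big\}.$$
The function $\sigma$ is concave on $[1,m_2]$ and on each $[m_r,m_{r+1}]$. Checking the endpoints gives
$$m\mu+\sigma(m)\ge2\lambda(\mu)\qquad(m\ge1).\tag{3.2}$$

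**Lemma 3.2.** *One has $\int_0^1d\mu/\lambda(\mu)<3.96$.*

*Proof.* We have $2\lambda(\mu)=1$ for $\mu\ge1/2$. The lines $m_r\mu+\sigma_r$ with indices $r$ and $r+1$ cross at $\mu=1/6$ when $r=2$, and at $\mu=2/(r^2(r+3))$ when $r\ge3$. These points decrease to $0$. The heights of the crossings are
$$y_2=\frac12,\qquad y_r=\frac{3r^2+3r+2}{r^2(r+1)(r+3)}\quad(r\ge3).$$
With $y_1=1$, the integral therefore equals
$$1+\sum_{r\ge2}\frac2{m_r}\log\frac{y_{r-1}}{y_r}.$$
The terms with $2\le r\le10$ are at most
$$0.9242,\ 0.8357,\ 0.2725,\ 0.1697,\ 0.1160,\ 0.0844,\ 0.0642,\ 0.0505,\ 0.0408,$$
and these numbers sum to $2.558$. The quantity
$$r(r+2)y_r=3-\frac{3r+4}{r+1}\cdot\frac{r-1}{r(r+3)}$$
increases for $r\ge3$. So for $r\ge11$ we have $\log(y_{r-1}/y_r)\le\frac1{r-1}+\frac1{r+1}$, and the $r$th term is at most $4/(r(r-1))$. These bounds sum to $0.4$. $\blacksquare$

## 4. An entangled estimate

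This section and the next prove the following.

**Proposition 4.1.** *Let $0<\mu,c<1$ and $0<\varepsilon<1/100$, and let $k$ be large in terms of these. Suppose that $0\le s'<s\le4k$ and*
$$\Delta(s)\ge(\mu+c)k,\qquad s\ge2(1-\mu+c)k.$$
*Then $\Delta(s)\le\Delta(s')-(s-s')\lambda(\mu)+41\varepsilon k$.*

Take $n$ large in terms of $k$, and put
$$\lambda=\lambda(\mu),\quad J=\lceil1/(\varepsilon\mu)\rceil,\quad t=J\varepsilon,\quad\eta=\frac{c\varepsilon}{10t},\quad b=\lfloor\varepsilon n/k\rfloor,\quad R_j=\lceil Y^{\mu k}\rceil^{jb}.$$
A *direction* is an ordered partial product $u=p_1\cdots p_{Jb}$. Write $u_j=p_1\cdots p_{jb}$ for $0\le j\le J$. Then
$$Jb\le\varepsilon n,\qquad u\le P^{t/k},\qquad u_j^k\le P^{j\varepsilon},\qquad R_j\ge P^{\mu j\varepsilon-\varepsilon}.$$
We say that $z$ *avoids* $u$ if $(z,u)=1$ and $z$ uses every class used by $u$. In that case every $x$ divisible by $z$ is coprime to $u$.

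The *$j$-cells* of a set $C\subset A_u$ are its nonempty intersections with cosets of $A_{u_j}$. The *content* of $C$ is
$$[C]=\max_{0\le j\le J}R_j\cdot\#\{j\text{-cells of }C\}.$$
Content is monotone, subadditive and translation invariant, and $[C]\ge|C|$. It is close to $|C|$ when, for each $j$, the average $j$-cell has roughly $R_j$ elements or more.

**Lemma 4.2.** *Let $z$ avoid the directions $v_1,v_2,v_3$, with $\omega(z)\le2\varepsilon n$. Let $C_i\subset A_{v_i}$, and let $\phi_{12},\phi_{13},\phi_{23}$ have modulus at most $1$. Then for every $\alpha$,*
$$\Big|\sum_{a_i\in C_i}\phi_{12}(a_1,a_2)\phi_{13}(a_1,a_3)\phi_{23}(a_2,a_3)\,g_z(\alpha+a_1+a_2+a_3)\Big|\le P^{6\varepsilon-\lambda}[C_1][C_2][C_3].$$

*Proof.* **Padding.** Let $C\subset A_u$. Choose sets $B_p\subset A_p$ of size $\lceil Y^{\mu k}\rceil$, and let $\pi_j$ set the coordinates at the primes $p\mid u_j$ to zero. The set
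$$\bigcup_{j=0}^J\Big(\pi_jC+\sum_{p\mid u_j}B_p\Big)$$
contains $C$ and has at most $(J+1)[C]$ elements. Each of its $j$-cells has at least $R_j$ elements.

Replace each $C_i$ by this set, and extend the kernels $\phi$ by zero. With $x$ conditioned on $z\mid x$, it now suffices to prove
$$\mathcal T:=\mathbb E_x\Big|\mathbb E_{a_i\in C_i}\phi_{12}\phi_{13}\phi_{23}\,e((a_1+a_2+a_3)x^k)\Big|\ll P^{5\varepsilon-\lambda}.\tag{4.1}$$

**The arithmetic input.** Let $\Gamma$ be a positive semidefinite matrix indexed by a $j$-cell of $C_i$. We claim that
$$\mathbb E_x\sum_{a,a'}\Gamma(a,a')e((a-a')x^k)\le P^{3\varepsilon}\Big(\operatorname{tr}\Gamma+P^{-\sigma(j\varepsilon)}\sum_{a,a'}|\Gamma(a,a')|\Big).\tag{4.2}$$
The inner sum is nonnegative for every integer $x$. Our random $x$ is coprime to $v_i$ and takes each value with probability $\ll P^{2\varepsilon+\xi-1}$. So the left side is $\ll P^{2\varepsilon+\xi}\sum\Gamma(a,a')S_{v_i}(a-a')$. The pairs with $v_i(a-a')=0$ contribute at most $v_i\operatorname{tr}\Gamma$ to this sum, and Lemma 3.1 applies to the others. Since $v_i\le P^{t/k}$, the claim follows.

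**Singular values.** Call a kernel $\phi$ *tame* if each row and each column has mean square at most $1$. On a product $Q\times Q'$ of $j$-cells, take the singular value decomposition
$$\phi(a,a')=\sum_i\varsigma_i\psi_i(a)\psi_i'(a').$$
Here $\varsigma_i\ge0$, and both families are orthonormal for the uniform probability measures. Put $\|\phi\|_{(j)}=\mathbb E_{Q,Q'}\sum_i\varsigma_i$. Cells are always chosen independently, with probability proportional to their size.

The triangle inequality for the trace norm, followed by Cauchy's inequality for each rank one term, gives $\|\phi\|_{(j-1)}\le\|\phi\|_{(j)}$.

Given a level $j$ and a threshold $\theta$, split a tame kernel as $\phi=\phi^\flat+\phi^\sharp$, where $\phi^\flat$ collects the terms with $\varsigma_i\le\theta$. Both parts are tame, since $\mathbb E_{a'\in Q'}|\phi(a,a')|^2=\sum_i\varsigma_i^2|\psi_i(a)|^2$, and likewise for columns. Also $\|\phi^\sharp\|_{(j)}\le1/\theta$.

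**The estimate at one level.** Let all three kernels be tame. Suppose that either $\theta=1$, or all singular values of $\phi_{13}$ and $\phi_{23}$ at level $j$ are at most $\theta$. We claim that
$$\mathcal T\le P^{3\varepsilon}\big(\|\phi_{12}\|_{(j)}/R_j+\theta P^{-\sigma(j\varepsilon)}\big).\tag{4.3}$$

Take the averages over the cells $Q_1,Q_2,Q_3$ and over $a_3\in Q_3$ outside the absolute value. Expand $\phi_{12}$ and apply Cauchy's inequality. This gives $\mathcal T^2\le\mathcal T_1\mathcal T_2$, where
$$\mathcal T_1=\mathbb E_{Q_1,Q_2,Q_3}\,\mathbb E_x\,\mathbb E_{a,a'\in Q_1}\Gamma_2(a,a')\Gamma_3(a,a')e((a-a')x^k),$$
$$\Gamma_2(a,a')=\sum_i\varsigma_i\psi_i(a)\overline{\psi_i(a')},\qquad\Gamma_3(a,a')=\mathbb E_{a_3\in Q_3}\phi_{13}(a,a_3)\overline{\phi_{13}(a',a_3)},$$
and $\mathcal T_2$ is defined symmetrically. The entrywise product $\Gamma_2\Gamma_3$ is positive semidefinite, so (4.2) applies.

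We have $|Q_1|\ge R_j$, $\mathbb E_{Q_3}\Gamma_3(a,a)\le1$ and $\mathbb E_a\Gamma_2(a,a)=\sum\varsigma_i$. So the trace term contributes at most $P^{3\varepsilon}\|\phi_{12}\|_{(j)}/R_j$.

For the other term, let $e_i$ be the mean square of $\phi_{1i}$ on $Q_1\times Q_i$. The mean square of $\Gamma_2$ is $e_2$. That of $\Gamma_3$ is the sum of the fourth powers of the singular values of $\phi_{13}$. This is always at most $e_3^2$, and it is at most $\theta^2e_3$ under the second hypothesis. For fixed $Q_1$, the variables $e_2,e_3$ are independent with means at most $1$. By Cauchy's inequality the mean of $|\Gamma_2\Gamma_3|$ is at most $\theta$. The same bounds hold for $\mathcal T_2$, which proves (4.3). By symmetry, any of the three kernels can play the role of $\phi_{12}$.

**Overlapping ranges.** Put $\theta_j=P^{\sigma(j\varepsilon)-\lambda}$ for $1\le j\le J$, and $\theta_{J+1}=P^{-\lambda}$. Let $j_0\ge1$ be the largest $j$ with $\theta_j\ge1$. Then
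$$\theta_{j+1}R_j\ge P^{\lambda-2\varepsilon}\qquad(j_0\le j\le J).\tag{4.4}$$
For $j<J$ this follows from (3.2), because $\sigma((j+1)\varepsilon)<\lambda\le1/2$ forces $(j+1)\varepsilon>1$. For $j=J$ it follows from $\mu t\ge1$.

Let $\beta_j$ be the supremum of $\mathcal T$ over tame triples in which some member has $\|\phi\|_{(j)}\le1/\theta_{j+1}$. By (4.3) with $\theta=1$ and (4.4), we have $\beta_{j_0}\le2P^{5\varepsilon-\lambda}$.

For $j_0<j\le J$, suppose the member in question is $\phi_{12}$. Split the other two kernels at level $j$ with threshold $\theta_j$:
$$\phi_{13}\phi_{23}=\phi_{13}^\flat\phi_{23}^\flat+\phi_{13}^\flat\phi_{23}^\sharp+\phi_{13}^\sharp\phi_{23}.$$
Apply (4.3) to the first term. Each other term contains a kernel with $\|\phi\|_{(j-1)}\le1/\theta_j$. Hence $\beta_j\le2P^{5\varepsilon-\lambda}+2\beta_{j-1}$.

Finally, split the original $\phi_{12}$ at level $J$ with threshold $\theta_{J+1}$. The part $\phi_{12}^\flat$ contributes at most $P^{-\lambda}$, by its operator norm. The part $\phi_{12}^\sharp$ contributes at most $\beta_J$. This proves (4.1). $\blacksquare$

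## 5. Proof of Proposition 4.1

Put $K=P^{1/k}$. In this section, constants in $O(\cdot)$ that occur **in exponents** depend only on $\mu,c,\varepsilon$, and not on $k,n,Y$. Write $X\lesssim X'$ for $X\le K^{O(1)}X'$. The letter $\Lambda$ denotes a quantity $K^{O(\sqrt k)}$, not always the same one. Thus $\Lambda\le P^\varepsilon$ and $\Lambda^{\sqrt k}=P^{O(1)}$.

Put $W=Y^{(1-\mu)k}$. The hypotheses give
$$W\le Y^{s/2-ck},\qquad W^{Jb}\le P^t,\qquad s\ge2ck.\tag{5.1}$$

### 5.1. A finite model

Let $s_*$ stand for either $s$ or $s'$. By (2.1) and the definition of $\Delta$, there are arbitrarily large $n$, and for each of them arbitrarily large $Y$ and a choice of classes, such that for all $z$,
$$\int_0^1|g|^s\ge P^{\Delta(s)-k-1},\qquad\int_0^1|g_z|^{s_*}\le P^{\Delta(s_*)-k+1}Y^{(k-\Delta(s_*))\omega(z)}.$$
Here $Y^{k-\Delta(s_*)}\le WY^{-ck}$. There are at most $2P$ pairs $(z,s_*)$. By averaging, some coset $\Omega\subset\mathbb R/\mathbb Z$ of the finite group $\bigoplus_pA_p$, the sum being over all primes in the classes, has $I:=\mathbb E_\Omega|g|^s>0$ and
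$$\mathbb E_\Omega|g_z|^{s_*}\le P^{4+\Delta(s_*)-\Delta(s)}(WY^{-ck})^{\omega(z)}I\qquad\text{for all }z,s_*.\tag{5.2}$$
Fix a base point, so that $\Omega$ has a coordinate in each $A_p$.

### 5.2. Configurations

Let each of $v_1,v_2$ be a direction or $1$, using disjoint sets of classes. The one-element group $A_1$ is given content $1$.

A *line* is a coset of $A_{v_1}$ in $\Omega$, and a *plane* is a coset of $A_{v_1v_2}$. The coordinates label the points of a line by $A_{v_1}$, and the lines of a plane by $A_{v_2}$. Write $f(\ell,a)$ for the value of $f$ at the point of $\ell$ labelled $a$. For a set $E$ of lines, $\operatorname{dens}(E)$ is its proportion among all lines.

For nonempty $C\subset A_{v_1}$ put
$$\gamma(C)=|C|^{1/2-2\eta}[C]^{1/2},\qquad\langle f,f'\rangle_{\ell,C}=\frac1{\gamma(C)}\sum_{a\in C}f(\ell,a)\overline{f'(\ell,a)},$$
with associated seminorm $\|f\|_{\ell,C}$.

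A *configuration* for $(v_1,v_2)$ consists of:

- a partial product $z$ avoiding $v_1$ and $v_2$, and a level $\tau>0$;
- a nonempty set $E$ of lines, partitioned into *clusters*, each lying in one plane;
- for each cluster $D$, a *colour* $C\subset A_{v_1}$ such that $\|g_z\|_{\ell,C}\ge\tau$ for all $\ell\in D$.

For $\ell\in E$ we omit $C$ from the notation when it is the colour of $\ell$. For $Z\ge1$, the *score* of a configuration is
$$\tau^s\operatorname{dens}(E)\,W^{-\omega(z)}\rho^{\sqrt k},\qquad\text{where}\quad\rho=\min_D\frac{|D|}{\max([D],Z)}\le1.$$
Let $\Psi(v_1,v_2,Z)$ be the largest score. It is attained whenever a configuration exists, because $\Omega$ is finite.

**Lemma 5.1.** *Suppose a configuration has score at least $IP^{-O(\sqrt k)}$. Then*
$$\omega(z)\le\varepsilon n,\qquad\tau^{s-s'}\ge P^{\Delta(s)-\Delta(s')-\varepsilon k}.$$
*Also, every $E'\subset E$ with $|E'|\gtrsim|E|$ contains a line whose colour satisfies $[C]\le P^\varepsilon|C|$.*

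*Proof.* Let $\kappa\ge1$ be the least value of $[C]/|C|$ on $E'$. Each line of $E'$ has at most $P^t$ points, and at one of them $|g_z|\ge\tau P^{-\eta t}\kappa^{1/4}$. Insert this in (5.2) and use the lower bound for the score. For large $k$ we obtain
$$\kappa^{s_*/4}\,\tau^{s_*-s}\,Y^{ck\omega(z)}\le P^{5\eta tk+\Delta(s_*)-\Delta(s)}.$$
Here $5\eta tk=c\varepsilon k/2$. The case $s_*=s$ bounds $\omega(z)$ and $\kappa$. The case $s_*=s'$ bounds $\tau$. $\blacksquare$

### 5.3. Producing a new direction

Let $u$ be a direction in classes not used by $z$. A *fibre* is an $A_u$-orbit of lines. Its lines are labelled by $A_u$, so its subsets have a content.

**Lemma 5.2.** *Take a configuration of maximal score, and suppose $\omega(z)\le\varepsilon n$. There are coprime directions $u,u'$ using the same classes, none used by $z$, and a set $E'\subset E$ with $|E'|\gtrsim|E|$, with the following properties.*

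(a) *For $\ell\in E'$ one has $\operatorname{Re}\langle g_{zu'},g_{zu}\rangle_\ell\ge\tau^2/2$ and $\|g_{zu}\|_\ell\lesssim\tau$.*

(b) *If $E''\subset E'$ and $|E''|\gtrsim|E|$, then at least half of $E''$ lies in fibres $F$ with $0<[F\cap E'']\le\Lambda|F\cap E''|$.*

We call the fibres in (b) *full* for $E''$.

*Proof.* Fix an ordered list of $Jb$ classes not used by $z$. Below, $d$ and $w$ are partial products from these classes. There are at most $V=Y^{Jb}\le K^t$ of them.

**Covering.** Given $d$, $\tau'>0$ and $0<\kappa\le1$, we construct an $A_d$-invariant set $U$ of lines with two properties. It contains all but at most $\kappa|E|$ of the lines in $E_0=\{\ell\in E:\|g_{zd}\|_\ell\ge\tau'\}$, and
$$|U|\le\kappa^{-\sqrt k}(\tau/\tau')^sW^{\omega(d)}|E|.\tag{5.3}$$

Start with $U=\emptyset$. While some cluster $D$ has $|D\cap E_0\setminus U|\ge\kappa|D|$, add to $U$ all $A_d$-translates of $D\cap E_0\setminus U$, as new clusters with the colour of $D$. These translates lie in different planes and are disjoint from the old $U$. Since $g_{zd}$ is $A_d$-invariant, the final $U$, if nonempty, is a configuration with partial product $zd$ and level $\tau'$. Its value of $\rho$ is at least $\kappa$ times the old one. Maximality gives (5.3).

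**Two applications.** First take $d>1$, $\kappa=Y^{-2\omega(d)}$ and $\tau'=\tau Y^{(1/2-c/8)\omega(d)}$. By (5.1),
$$|U|\le Y^{(2\sqrt k-ck/2)\omega(d)}|E|,$$
so $|E_0|\le2Y^{-2\omega(d)}|E|$. Summing over $d$, all but $o(|E|)$ lines of $E$ satisfy
$$\|g_{zd}\|_\ell\le\tau Y^{(1/2-c/8)\omega(d)}\qquad\text{for all }d>1.\tag{5.4}$$

Next let $1\le j\le J$. Let $w$ use exactly the first $jb$ classes of the list, and let $d\ge1$ use only later ones. Apply the covering to $wd$, with $\kappa=V^{-2}$ and $\tau'=\tau Y^{\omega(d)/2-1}$. Let $U(w)$ be the union over $d$ of the resulting sets. It is $A_w$-invariant, and by (5.1),
$$|U(w)|\le V^{2\sqrt k+1}Y^sW^{jb}|E|\le\Lambda W^{jb}|E|.\tag{5.5}$$
All but $o(|E|)$ lines of $E$ satisfy, for all such $w$ and $d$,
$$\ell\notin U(w)\ \Longrightarrow\ \|g_{zwd}\|_\ell\le\tau Y^{\omega(d)/2-1}.\tag{5.6}$$

**Correlation.** Fix a line satisfying (5.4) and (5.6), and put $\tau_1=\|g_z\|_\ell\ge\tau$. Let $u,u'$ be independent uniformly random directions on our list of classes. By inclusion–exclusion,
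$$\beta(u):=\mathbb E_{u'}1_{(u,u')=1}\langle g_{zu'},g_{zu}\rangle_\ell=\sum_{d\mid u}(-N)^{-\omega(d)}\langle g_{zd},g_{zu}\rangle_\ell.$$
With $d_2$ running over partial products from the classes after the first $jb$, it follows that
$$\mathbb E(\beta(u)\mid u_j=w)=\sum_{d_1\mid w}\sum_{d_2}(-N)^{-\omega(d_1d_2)}N^{-\omega(d_2)}\langle g_{zd_1d_2},g_{zwd_2}\rangle_\ell.$$

For $j=0$, the term $d_2=1$ equals $\tau_1^2$. By (5.4), the other terms total at most
$$\tau^2\sum_{d_2>1}(Y^{1-c/4}N^{-2})^{\omega(d_2)}=o(\tau_1^2).$$
For $j\ge1$ and $\ell\notin U(w)$, (5.4) and (5.6) bound the whole expression by
$$\tau_1^2Y^{-1}\sum_{d_1\mid w}(Y^{1/2}N^{-1})^{\omega(d_1)}\sum_{d_2}(Y^{1-c/8}N^{-2})^{\omega(d_2)}=o(\tau_1^2).$$

Sort the $u$ for which $\ell\notin U(u_j)$ for some $j$ by the least such $j$. Each of these events depends only on $u_j$, so together they contribute $o(\tau_1^2)$ to $\mathbb E\beta(u)$. Hence there are coprime $u,u'$ with
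$$\ell\in\bigcap_{j=1}^JU(u_j),\qquad\operatorname{Re}\langle g_{zu'},g_{zu}\rangle_\ell\ge\tau^2/2.$$
One pair $u,u'$ serves for a set $E'$ of at least $|E|/(2V^2)$ lines. With (5.4), this proves (a).

The set $E'$ meets at most $|U(u_j)|u_j^{-k}$ orbits of $A_{u_j}$. By (5.5), this number is at most $\Lambda|E|/R_j$. Thus $\sum_F[F\cap E']\le\Lambda|E|$, and (b) follows by Markov's inequality. $\blacksquare$

### 5.4. The first direction

Take $v_1=v_2=Z=1$, so that lines are points. If $\tau_i$ is the $i$th largest value of $|g|$ on $\Omega$, then $\tau_i^s\,i/|\Omega|\le\Psi(1,1,1)$. Therefore
$$\Psi(1,1,1)\ge I/(1+\log|\Omega|)\ge I/P.$$
By Lemma 5.1 we may apply Lemma 5.2. Part (a) gives $|g_{zu'}|\gtrsim\tau$ on $E'$.

**From now on $v_1$ is this direction $u$.** The fibres become lines. Give each fibre $F$ that is full for $E'$ the colour $C=F\cap E'$. Then $\|g_{zu'}\|_{F,C}\ge\tau/\Lambda$, and these lines have density at least $\operatorname{dens}(E')/2$. Hence
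$$\Psi^*:=\Psi(v_1,1,1)\ge IP^{-O(\sqrt k)}.\tag{5.7}$$

### 5.5. One colour for a whole fibre

**Lemma 5.3.** *Suppose $\Psi(v_1,v_2,Z)\ge\Psi^*P^{-O(1)}$. Apply Lemma 5.2 to a configuration of maximal score, and put $f=g_{zu'}$ and $h=g_{zu}$. One can shrink $E'$, keeping $|E'|\gtrsim|E|$, so that the following holds.*

*There are numbers $X,X',\delta$ with*
$$1\le X\le P^t,\qquad X\le X'\le2P^\varepsilon X,\qquad\delta^2X=\tau^2X^{1/2-2\eta}X'^{1/2},$$
*and sets $T_\ell\subset A_{v_1}$ depending only on the fibre containing $\ell$. For every $\ell\in E'$, with colour $C$,*
$$|C|\le2X,\qquad|T_\ell|\lesssim X,\qquad[T_\ell]\lesssim X',\tag{5.8}$$
$$\sum_{a\in C}|f(\ell,a)|^2\lesssim\delta^2X,\qquad|h(\ell,a)|\lesssim\delta\quad(a\in T_\ell),\tag{5.9}$$
$$\operatorname{Re}\sum_{a\in C\cap T_\ell}f(\ell,a)\overline{h(\ell,a)}\ge\delta^2X/3.\tag{5.10}$$

*Proof.* Lemmas 5.1 and 5.2 apply by (5.7). By the definition of $\Psi^*$, the lines with $\max_T\|h\|_{\ell,T}\ge L\tau$ have density at most
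$$\Psi^*(L\tau)^{-s}W^{\omega(z)+Jb}\le P^{O(1)}L^{-s}\operatorname{dens}(E).$$
The same holds for $f$. Since $s\ge2ck$, we can choose $L=K^{O(1)}$ so that removing all these lines costs at most half of $E'$.

By pigeonholing, we may also assume that all colours on $E'$ satisfy $X\le|C|<2X$ and $X'\le[C]<2X'$, where $X$ and $X'$ are powers of $2$. Lemma 5.1 gives $X'\le2P^\varepsilon X$. On every line of $E'$ we now have
$$\sum_C|f|^2\le2L^2\delta^2X,\qquad\operatorname{Re}\sum_Cf\bar h\ge\delta^2X/2,$$
and, for every $T\subset A_{v_1}$,
$$\sum_T|h|^2\le L^2\delta^2X\,(|T|/X)^{1/2-2\eta}([T]/X')^{1/2}.\tag{5.11}$$

Fix a fibre meeting $E'$. The function $h(\ell,\cdot)$ is the same on all its lines. Put $\zeta=1/(200L^2)$ and start with $T=\emptyset$. While some set $C$ with $|C|\le2X$ and $[C]\le2X'$ has $\sum_{C\setminus T}|h|^2>\zeta\delta^2X$, replace $T$ by $T\cup C$. After $i$ steps, (5.11) gives $i\zeta\le L^2(2i)^{1-2\eta}$. So the process stops with $i\lesssim1$.

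Let $T'=\{a\in T:|h|>L'\delta\}$, where $L'\ge1$. Applying (5.11) to $T$ gives $|T'|\lesssim X/L'^2$. Applying it to $T'$ then gives $\sum_{T'}|h|^2\le\zeta\delta^2X$, for a suitable $L'=K^{O(1)}$.

Put $T_\ell=T\setminus T'$, and put $T_\ell=\emptyset$ on fibres that miss $E'$. Then (5.8) and (5.9) hold. Cauchy's inequality gives
$$\sum_{C\setminus T_\ell}|fh|\le(4L^2\zeta)^{1/2}\delta^2X<\delta^2X/6,$$
which proves (5.10). $\blacksquare$

We write $T_F$ for the set attached to the fibre $F$. By (5.8), for any function $\varphi$ and any line $\ell$,
$$\sum_{a\in T_F}|\varphi(\ell,a)|^2\gtrsim\delta^2X\ \Longrightarrow\ \|\varphi\|_{\ell,T_F}\gtrsim\tau.\tag{5.12}$$

### 5.6. The second direction

Apply Lemma 5.3 with $v_2=Z=1$. **From now on $v_2$ is the resulting direction $u$.** The fibres become planes. For each fibre $F$ that is full for $E'$, make $F\cap E'$ a cluster with colour $T_F$.

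By (5.8)–(5.10), Cauchy's inequality and (5.12), we have $\|f\|_{\ell,T_F}\gtrsim\tau$ on this cluster. This gives a configuration with partial product $zu'$, level $\gtrsim\tau$ and $\rho\ge1/\Lambda$. Hence
$$\Psi(v_1,v_2,1)\ge\Psi^*P^{-O(1)}.\tag{5.13}$$

### 5.7. The third direction

**Lemma 5.4.** *Suppose $\Psi(v_1,v_2,Z)\ge\Psi^*P^{-B}$, where $k$ is also large in terms of $B$. Then either the conclusion of Proposition 4.1 holds, or $\Psi(v_1,v_2,ZP^\varepsilon)\ge\Psi^*P^{-B'}$. Here $B'$ depends only on $B,\mu,c,\varepsilon$.*

*Proof.* Constants in exponents may now depend on $B$. Take a configuration of maximal score. Forgetting its clusters gives a configuration for $(v_1,1)$, so
$$\rho\ge P^{-B/\sqrt k}.\tag{5.14}$$
Apply Lemma 5.3. Replace each cluster $D$ by $D\cap E'$, and discard those that shrink by a factor greater than $2|E|/|E'|$. At least half of $E'$ remains, and each remaining cluster has $\max([D],Z)\le\Lambda|D|$.

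**Partners.** Fix a cluster $D$ with colour $C$. Let $\pi(a)$ be the proportion of $\ell\in D$ with $a\in T_\ell$. On average over $\ell\in D$, at most $2X\pi_0$ elements $a\in C\cap T_\ell$ have $\pi(a)<\pi_0$. By (5.9) and Cauchy's inequality, their average contribution to (5.10) is $\lesssim\pi_0^{1/2}\delta^2X$. Choose $\pi_0\gtrsim1$ so that this contribution is at most $\delta^2X/6$.

Put $\phi_D(a)=\pi_0/\pi(a)$ if $a\in C$ and $\pi(a)\ge\pi_0$, and $\phi_D(a)=0$ otherwise. For $\ell_0,\ell\in D$ put
$$\chi(\ell_0,\ell)=\operatorname{Re}\sum_{a\in T_{\ell_0}\cap T_\ell}\phi_D(a)f(\ell,a)\overline{h(\ell,a)}.$$
Averaging first over $\ell_0$ shows that the mean of $\chi$ is at least $\pi_0\delta^2X/6$. Also $|\chi|\lesssim\delta^2X$. Define
$$D(\ell_0)=\{\ell\in D:\chi(\ell_0,\ell)\ge\pi_0\delta^2X/12\}.$$
Then $|D(\ell_0)|\gtrsim|D|$ for $\gtrsim|D|$ of the lines $\ell_0\in D$.

Let $E''$ be the set of these lines, taken over all clusters. Then $|E''|\gtrsim|E|$, and for $\ell_0\in E''$,
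$$\max([D(\ell_0)],Z)\le\Lambda|D(\ell_0)|.\tag{5.15}$$
By Cauchy's inequality and (5.9),
$$\sum_{a\in T_{\ell_0}}|h(\ell,a)|^2\gtrsim\delta^2X\qquad(\ell\in D(\ell_0)).\tag{5.16}$$

Regard each $D(\ell_0)$ as a set of labels in $A_{v_2}$. For each fibre $F$ that is full for $E''$, build a set $D_F\subset A_{v_2}$ as follows. Start with the empty set. Add a set $D(\ell_0)$, with $\ell_0\in F\cap E''$, as long as at least half of one such set is new. At the end, $D_F$ contains at least half of each of these sets, and $[D_F]\le\Lambda|D_F|$ by (5.15).

**Case 1: every full fibre has $|D_F|>ZP^\varepsilon$.** Consider the planes that contain a line of $E''$ lying in a full fibre. There are at least $|E''|/(2P^t)$ of them. In each, choose one such line, with fibre $F$. Take as a cluster the lines of that plane labelled by $D_F$, and give it the colour $T_F$.

Each line $\ell$ of this cluster is an $A_u$-translate of a line in $D(\ell_0)$, for some $\ell_0\in F\cap E''$. Since $h$ is $A_u$-invariant, (5.16) and (5.12) give $\|h\|_{\ell,T_F}\gtrsim\tau$.

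We obtain a configuration with partial product $zu$, level $\gtrsim\tau$ and density at least $P^{-O(1)}\operatorname{dens}(E)$. Relative to $ZP^\varepsilon$ it has $\rho\ge1/\Lambda$. This gives the second alternative.

**Case 2: some full fibre has $|D_F|\le ZP^\varepsilon$.** Consider the coset of $A_{v_1v_2u}$ that contains the lines of $F$. Write its points as $\alpha+a_1+a_2+a_3$, where $a_1,a_2,a_3$ are the coordinates in $A_{v_1},A_{v_2},A_u$. Put
$$C_1=T_F,\qquad C_2=D_F,\qquad C_3=F\cap E''.$$
Each $a_3\in C_3$ labels a line $\ell_0\in F$, which lies in a cluster $D$. Let $\ell$ be the line with coordinates $(a_2,a_3)$, and put
$$\phi_{13}(a_1,a_3)=\phi_D(a_1),\qquad\phi_{23}(a_2,a_3)=1_{D(\ell_0)}(a_2),\qquad\phi_{12}(a_1,a_2)=\frac{1_{T_\ell}(a_1)\overline{h(\ell,a_1)}}{L'\delta},$$
with $L'$ as in the proof of Lemma 5.3. The last function does not depend on $a_3$, because $h$ and $T_\ell$ are constant along fibres. All three functions have modulus at most $1$.

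Apply Lemma 4.2 to $f=g_{zu'}$, noting that $zu'$ avoids $v_1,v_2,u$ and that $\omega(zu')\le2\varepsilon n$. The real part of the sum in that lemma is
$$\frac1{L'\delta}\sum_{\ell_0\in F\cap E''}\ \sum_{\ell\in D(\ell_0)\cap D_F}\chi(\ell_0,\ell)\ge\Lambda^{-1}\delta XZ|C_3|.$$
On the other hand, $[C_1][C_2][C_3]\le\Lambda P^{2\varepsilon}XZ|C_3|$. Hence $\delta\le\Lambda P^{8\varepsilon-\lambda}$, and so
$$\tau\le\delta X^\eta\le P^{10\varepsilon-\lambda}.$$
Lemma 5.1 now gives $\Delta(s)-\Delta(s')-\varepsilon k\le(s-s')(10\varepsilon-\lambda)$. Since $s\le4k$, the conclusion of Proposition 4.1 follows. $\blacksquare$

Start from (5.13) and apply Lemma 5.4 with $Z=1,P^\varepsilon,\dots,P^{J\varepsilon}$. All the constants $B$ that arise depend only on $\mu,c,\varepsilon$. If the second alternative always held, we would reach $Z=P^{t+\varepsilon}$. A cluster has at most $P^t$ lines, so then $\rho\le P^{-\varepsilon}$. For large $k$ this contradicts (5.14). Proposition 4.1 is proved. $\blacksquare$

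## 6. Proof of Theorem 2

**Lemma 6.1.** *One has $\Delta(3.96k)/k\to0$ as $k\to\infty$.*

*Proof.* Fix a large integer $H$. For $0\le i<H$ put $\mu_i=1-i/H$, and define
$$s_0=0,\qquad s_i=s_{i-1}+\frac1{H\lambda(\mu_i)}+\frac1{H^2}.$$
By monotonicity and Lemma 3.2, $s_{H-1}\le\int_0^1d\mu/\lambda(\mu)+1/H<3.96$.

We show by induction that $\limsup_k\Delta(s_ik)/k\le\mu_i$. This is trivial for $i=0$. Suppose it holds for $i-1$ and fails for $i$. Then for some $0<c\le1/(2H^2)$ we have $\Delta(s_ik)\ge(\mu_i+c)k$ for infinitely many $k$. Since $\lambda\le1/2$, we also have $s_i\ge2(1-\mu_i+c)$. Proposition 4.1 gives $\mu_i+c\le\mu_{i-1}-1/H+41\varepsilon$, which is false for small $\varepsilon$.

Hence $\limsup_k\Delta(3.96k)/k\le1/H$ for every large $H$. $\blacksquare$

The remaining excess is removed by the method of Chow and Dietmann. The next lemma is a crude form of the recursion in [D1, §4], proved here for our sums.

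**Lemma 6.2.** *Let $k$ be large, $1\le m\le k^{1/10}$, $0<\nu\le1/(50m^2)$ and $s>s'\ge3k$. Then*
$$\Delta(s)\le\max\{4\nu k/m,\ \Delta(s')-(s-s')\nu\}.$$

*Proof.* Assume $\Delta(s)>0$, and let $n$ be large. The set where $|g|<P^{-\nu}$ contributes at most $P^{-\nu(s-s')}I_{s'}(n,Y)$ to $\int|g|^s$. By (2.1), the set where $|g_d|>Y^{\omega(d)/2}|g|$ for some $d>1$ contributes
$$\ll\sum_{1\le i\le n}Y^{-ki}I_s(n-i,Y).$$
Let $\mathcal B$ be the rest of $\mathbb R/\mathbb Z$.

Put $b=\lfloor mn/k\rfloor$, and let $u$ use exactly the first $b$ classes. On $\mathcal B$,
$$\mathbb E_x1_{(x,u)=1}e(\alpha x^k)=\sum_{d\mid u}(-N)^{-\omega(d)}g_d(\alpha)=(1+o(1))g(\alpha).$$
Suppose a coset of $A_u$ contains $R$ points $\alpha_1,\dots,\alpha_R$ of $\mathcal B$. Align the phases of the displayed sums at these points, add them, and apply Cauchy's inequality in $x$. Since $N^{-n}\le Y/P$, we obtain
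$$R^2P^{-2\nu}\ll Y\sum_{i,j}|S_u(\alpha_i-\alpha_j)|.$$

Put $Q=Y^3P^{4\nu}$ and fix $i$. By Lemma 3.1, the differences with denominator $q\mid u$, $q\le Q$, contribute $\ll Q^{1/2}$ to the sum over $j$. Every other term is $\ll Q^{-1/2}$, because $u\le P^{m/k}$ and $\sigma(m)\ge1/(12m^2)$. It follows that $R\ll Y^3P^{4\nu}$.

Now $|g|^s\le\mathbb E_u|g_u|^s$, and $g_u$ is $A_u$-invariant. Hence
$$\int_{\mathcal B}|g|^s\ll Y^{3-kb}P^{4\nu}I_s(n-b,Y).$$
Combining the three contributions,
$$\Theta_s(n)\le\max\Big\{\Theta_{s'}(n)-\nu(s-s')n,\ \max_{n'<n}\Theta_s(n'),\ \Theta_s(n-b)+4\nu n+3\Big\}.$$

Take a sequence of $n$ along which $\Theta_s(n)/n\to\Delta(s)$. Replace each $n$ by the least $n'$ with $\Theta_s(n')\ge\Theta_s(n)$. The new sequence tends to infinity and gives the same limit. Along it, the middle term is smaller than the left side. Therefore
$$\Delta(s)\le\max\{\Delta(s')-\nu(s-s'),\ (1-m/k)\Delta(s)+4\nu\}.\qquad\blacksquare$$

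Suppose that $s'\ge3k$ and $\Delta(s')\le2\mu k$, with $0<\mu\le1$. Lemma 6.2, with $m=\min(\mu^{-1/3},k^{1/10})$ and $\nu=\mu m/50$, gives $\Delta(s'+50k/m)\le\mu k$.

By Lemma 6.1 we may start at $s'=3.96k$ with $\mu=10^{-15}$. Halve $\mu$ repeatedly until $\mu\le k^{-4}$. The total increase in $s'$ is at most
$$50k\big(5\cdot10^{-5}+O(k^{-1/10}\log k)\big)<0.005k.$$
This proves Theorem 2. $\blacksquare$

## 7. Proof of Theorem 1

Let $s=4k$ if $k$ is a power of $2$, and $s=\lfloor3.97k\rfloor$ otherwise. By (1.1), it suffices to show that every large integer $M$ is a sum of $s$ positive $k$th powers.

By Theorem 2 we can fix an odd $n\ge k^4$ with $\Theta_{s-2}(n)<2k^{-3}n$. Put
$$Y=\lfloor(M^{1/k}/2)^{1/(n+1)}\rfloor,\qquad X=Y^{n+1},$$
so that $M=(2^k+o(1))X^k$. Choose any classes, and define
$$f_1(\alpha)=\frac1X\sum_{X<y\le2X}e(\alpha y^k),\qquad f_2(\alpha)=\frac1Y\sum_{y\le Y}g(\alpha y^k).$$
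By orthogonality it suffices to prove
$$\int_0^1f_1(\alpha)^2f_2(\alpha)^{s-2}e(-\alpha M)\,d\alpha\gg X^{-k}.\tag{7.1}$$

Let $\mathfrak M(Q)$ be the set of $\alpha=a/q+\beta$ with $(a,q)=1$, $q\le Q$ and $|\beta|\le QX^{-k}$. Put $Q_0=Y^{1/10}$ and $Q_1=X^{1/10}$. For any integer $a$, partial summation gives
$$\frac1U\sum_{y\le U}e\big((a/q+\beta)y^k\big)=S(q,a)\int_0^1e(\beta U^ky^k)\,dy+O\big(q(1+U^k|\beta|)/U\big).\tag{7.2}$$
In particular, on $\mathfrak M(Q)$,
$$f_1(\alpha)=S(q,a)v(X^k\beta)+O(Q^2/X),\qquad v(\beta)=\int_1^2e(\beta y^k)\,dy\ll(1+|\beta|)^{-1}.\tag{7.3}$$

**Minor arcs.** Outside $\mathfrak M(Q_1)$, Dirichlet's theorem and (W) give $f_1\ll X^{-1/(10k^2)}$. By Minkowski's inequality,
$$\int_0^1|f_2|^{s-2}\le\int_0^1|g|^{s-2}\le X^{-k+3/k^3}.$$
So these arcs contribute $o(X^{-k})$.

**Intermediate arcs.** Let $Q_0\le Q\le Q_1$ and $\alpha\in\mathfrak M(2Q)\setminus\mathfrak M(Q)$, so that $\max(q,X^k|\beta|)>Q$. Put $U=X^{1/2}$. The variable in $f_2$ is a product of two independent integers in $[1,U]$, each taking any given value with probability $\ll X^\xi/U$.

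Apply Cauchy's inequality and (7.2). With $D=y_1^k-y_2^k$,
$$|f_2(\alpha)|^2\ll X^\xi\Big(\mathbb E_{y_1,y_2\le U}\Big(\frac{(q,D)}{q(1+U^k|\beta D|)}\Big)^{1/k}+\frac{Q^2}U\Big).$$
For $d\mid q$, the proportion of pairs with $d\mid D$ is $\ll d^{-1}\sum_{a\bmod d}|S(d,a)|^2\ll d^{-1/k}$. So the average is $\ll q^{\xi-1/k}$. Since $|D|\ge|y_1-y_2|^k$, the average is also $\ll U^{-1}+(X^k|\beta|)^{-1/k}\log X$. Hence
$$|f_2(\alpha)|^2\ll X^\xi Q^{-1/k}.$$

Next, as in Brüdern's pruning lemma [Br], orthogonality and the divisor bound give
$$\sum_{q\le2Q}\sum_{a\bmod q}|S(q,a)|^2\ll Q^{-1}\#\{q,y_1,y_2\le2Q:\ q\mid y_1^k-y_2^k\}\ll Q^{1+\xi}.$$
By (7.3), therefore, $\int_{\mathfrak M(2Q)}|f_1|^2\ll X^{\xi-k}Q$. The set $\mathfrak M(2Q)\setminus\mathfrak M(Q)$ thus contributes
$$\ll X^{\xi-k}Q^{1-(s-2)/(2k)}\ll X^{\xi-k}Q^{-1/2}.$$
Summing over dyadic $Q$, with $\xi$ small in terms of $n$, gives $o(X^{-k})$.

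**Major arcs.** On $\mathfrak M(Q_0)$ every $x$ is coprime to $q$. So (7.2) gives
$$f_2(\alpha)=S(q,a)w(X^k\beta)+O(Q_0^2/Y),\qquad w(\beta)=\mathbb E_x\int_0^1e(\beta(xy/P)^k)\,dy.$$
These arcs have measure $\ll Q_0^3X^{-k}$. By (7.3) and (S), they contribute $X^{-k}(\mathfrak S_s(M)\mathfrak J+o(1))$, where
$$\mathfrak J=\int_{\mathbb R}v(\beta)^2w(\beta)^{s-2}e(-\beta M/X^k)\,d\beta.$$

Let $\varrho$ be the density of $y_1^k+y_2^k$, for independent uniform $y_1,y_2\in[1,2]$. It is continuous, and positive on $(2,2^{k+1})$. By Fourier inversion, $\mathfrak J$ is an average of values $\varrho(M/X^k-y)$ with $0\le y\le s$. Hence $\mathfrak J\gg1$. Also $\mathfrak S_s(M)\gg1$ by (S). This proves (7.1), and with it Theorem 1. $\blacksquare$

## References

- [B] J. Bourgain, On the Vinogradov mean value, *Proc. Steklov Inst. Math.* 296 (2017), 30–40.
- [BDG] J. Bourgain, C. Demeter and L. Guth, Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three, *Ann. of Math.* 184 (2016), 633–682.
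- [Br] J. Brüdern, A problem in additive number theory, *Math. Proc. Cambridge Philos. Soc.* 103 (1988), 27–33.
- [BW1] J. Brüdern and T. D. Wooley, Pairs of diagonal quartic forms: the non-singular Hasse principle, *Quart. J. Math.* 74 (2023).
- [BW2] J. Brüdern and T. D. Wooley, On Waring's problem for larger powers, arXiv:2211.10380.
- [CD] S. Chow and R. Dietmann, A linear bound in Waring's problem, arXiv:2611.29821.
- [Da] H. Davenport, On Waring's problem for fourth powers, *Ann. of Math.* 40 (1939), 731–747.
- [D1] M. Davidson, Linear bounds and restricted moments in Waring's problem, arXiv:2611.38306.
- [D2] M. Davidson, Efficient differencing and linear bounds in the Waring–Siegel problem, arXiv:2611.38310.
- [HB] D. R. Heath-Brown, A new $k$-th derivative estimate for exponential sums via Vinogradov's mean value, arXiv:1601.04493.
- [HW] G. H. Hardy and E. M. Wright, *An Introduction to the Theory of Numbers*, 6th ed., Oxford, 2008.
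- [V1] R. C. Vaughan, A new iterative method in Waring's problem, *Acta Math.* 162 (1989), 1–71.
- [V2] R. C. Vaughan, *The Hardy–Littlewood Method*, 2nd ed., Cambridge, 1997.
- [W1] T. D. Wooley, Large improvements in Waring's problem, *Ann. of Math.* 135 (1992), 131–164.
- [W2] T. D. Wooley, Nested efficient congruencing and relatives of Vinogradov's mean value theorem, *Proc. London Math. Soc.* 118 (2019), 942–1016.
- [W3] T. D. Wooley, Explicit linear bounds in Waring's problem, preprint, November 2026 (known to me only through [D1, D2]).
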